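\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\pP}{\mathsf{P}}
\newcommand{\pL}{\mathsf{L}}
\newcommand{\pQ}{\mathsf{Q}}
\newcommand{\up}{\uparrow}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ch}{ch}

\begin{document}

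\title[Two-weight inequalities for multilinear operators]
{Two-weight inequalities for multilinear square functions and singular integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sigma_1,\dots,\sigma_m,w$ be locally finite Borel measures on $\Rn$, let $1<p_1,\dots,p_m<\infty$ and $0<p<\infty$. We determine when a multilinear square function with a nondegenerate, rapidly decaying kernel is bounded from
$$
L^{p_1}(\sigma_1)\times\dots\times L^{p_m}(\sigma_m)\quad\text{to}\quad L^p(w).
$$
This happens if and only if the measures satisfy a quadratic $A_{\vec P}$ condition and the operator satisfies a quadratic testing condition on indicators of cubes. For $p>1$ we prove the corresponding characterization for smooth, strongly elliptic multilinear Calder\'on--Zygmund operators, provided that no point is an atom of all the measures. No doubling, $A_\infty$ or energy condition is assumed. The proof rests on a pointwise domination of the main part of the operator by a quadratic sum of testing functions.
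\end{abstract}

\maketitle

\section{Introduction}

There are two basic questions about weighted inequalities for a given operator: how its norm depends on a Muckenhoupt weight, and for which measures it is bounded at all.

For multilinear operators, much is known about the first question. The class $A_{\vec P}$ was introduced in \cite{LOPTT}, and sharp bounds for multilinear Calder\'on--Zygmund operators were found by Li, Moen and Sun \cite{LMS}. Extending a theorem of Lerner \cite{Ler}, Bui and Hormozi \cite{BH} proved that multilinear square functions satisfy
$$
\|S_{\alpha,\psi}(\vec f)\|_{L^p(\nu_{\vec w})}\lesssim \alpha^{mn}[\vec w]_{A_{\vec P}}^{\max(\frac12,\frac{p_1'}p,\dots,\frac{p_m'}p)}\prod_{i=1}^m\|f_i\|_{L^{p_i}(w_i)} .
$$
Here the weight on the left is tied to the others by $\nu_{\vec w}=\prod_i w_i^{p/p_i}$. For unrelated weights, sufficient conditions of bump type were given in \cite{CHI}.

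The second question is the two-weight problem. Sawyer \cite{Saw} solved it for positive linear operators by testing on indicators of cubes, and Nazarov, Treil and Volberg \cite{NTV2} proposed the same approach for singular integrals. The Hilbert transform on $L^2$ was settled in \cite{LSSU,Lac,Hyt}. The higher dimensional theorems of \cite{SSU,LW,LSSW} assume an energy condition or restrict the geometry of the measures. Linear square functions on $L^2$ were treated by Lacey and Li \cite{LL}; see also \cite{CLX}. For $p\ne2$ one is led to the quadratic testing conditions of Vuorinen \cite{Vuo} and Hyt\"onen and Vuorinen \cite{HV}, which Sawyer and Wick \cite{SW} applied to doubling measures.

In the multilinear setting, characterizations are known for positive operators \cite{LS,Tan}. We know of none for square functions or singular integrals. The purpose of this paper is to give such characterizations.

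Throughout, $m\ge2$, and $\sigma_0=w,\sigma_1,\dots,\sigma_m$ are locally finite Borel measures on $\Rn$. We take $1<p_1,\dots,p_m<\infty$ and $0<p<\infty$, with no relation between them, and put $p_0=p'$ when $p>1$. Cubes are half-open and parallel to the axes. For $x=(x_0,\dots,x_m)$ we write
$$
\bar x=(x_0-x_1,\dots,x_0-x_m)\in\mathbb R^{mn},\qquad d(x)=|\bar x|.
$$
Kernels take values in a finite-dimensional Euclidean space. For an operator $U$, we denote by $\cN$ the best constant in
$$
\|U(f_1,\dots,f_m)\|_{L^p(w)}\le \cN\prod_{i=1}^m\|f_i\|_{L^{p_i}(\sigma_i)}
$$
for bounded functions with compact support.

We first describe the two conditions. For a finite family $a=(a_Q)$ of numbers indexed by cubes, let
$$
\|a\|_{i,2}=\Big\|\Big(\sum_Q|a_Q|^2\one_Q\Big)^{1/2}\Big\|_{L^{p_i}(\sigma_i)},\qquad
\|a\|_{i,\infty}=\Big\|\sup_Q|a_Q|\one_Q\Big\|_{L^{p_i}(\sigma_i)} .
$$
Given $s>0$, put $\rho(Q)=\ell(Q)^{-s}\prod_{i=1}^m\sigma_i(Q)$.

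\medskip
\noindent\emph{Muckenhoupt condition:} $\cA$ is the best constant such that, for $j=1,\dots,m$,
\begin{equation}\label{A}
\Big\|\Big(\sum_Q\rho(Q)^2\prod_{i=1}^m|a^i_Q|^2\,\one_Q\Big)^{1/2}\Big\|_{L^p(w)}\le\cA\,\|a^j\|_{j,2}\prod_{i\ne j}\|a^i\|_{i,\infty}.
\end{equation}

\noindent\emph{Testing condition:} $\cT$ is the best constant such that
\begin{equation}\label{T}
\Big\|\Big(\sum_{Q_1,\dots,Q_m}\big|U(a^1_{Q_1}\one_{Q_1},\dots,a^m_{Q_m}\one_{Q_m})\big|^2\Big)^{1/2}\Big\|_{L^p(w)}\le\cT\prod_{i=1}^m\|a^i\|_{i,2}.
\end{equation}

For a single cube, \eqref{A} reads
\begin{equation}\label{A1}
\ell(Q)^{-s}\,w(Q)^{1/p}\prod_{i=1}^m\sigma_i(Q)^{1/p_i'}\le\cA .
\end{equation}
This is the $A_{\vec P}$ condition when $s=mn$, $1/p=\sum_i1/p_i$, $w=\nu_{\vec w}$ and $\sigma_i=w_i^{1-p_i'}$. Condition \eqref{T} is the multilinear Marcinkiewicz--Zygmund inequality of \cite{GM}, restricted to indicators of cubes.

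We now define the square functions. Let $\psi$ be a measurable function on $(\Rn)^{m+1}$, and let $\delta,\gamma>0$.

\medskip
\noindent\emph{Size condition:}
\begin{equation}\label{size}
|\psi(x)|\le A(1+d(x))^{-mn-\delta}.
\end{equation}
\emph{Smoothness condition:} if $x$ and $x'$ differ only in one variable $x_i$ with $i\ge1$, and $|x-x'|\le1$, then
\begin{equation}\label{smooth}
|\psi(x)-\psi(x')|\le A|x-x'|^\gamma(1+d(x))^{-mn-\delta}.
\end{equation}
With $\Gamma_\alpha(x)=\{(y,t):|x-y|<\alpha t\}$, put
\begin{align*}
\psi_t(\vec f)(y)&=\frac1{t^{mn}}\int\psi\Big(\frac yt,\frac{y_1}t,\dots,\frac{y_m}t\Big)\prod_{i=1}^mf_i(y_i)\,d\sigma_i(y_i),\\
S_{\alpha,\psi}(\vec f)(x)&=\Big(\int_{\Gamma_\alpha(x)}|\psi_t(\vec f)(y)|^2\frac{dy\,dt}{t^{n+1}}\Big)^{1/2}.
\end{align*}
We call $\psi$ \emph{nondegenerate} if for each $j\ge1$ there are a vector $\zeta$, a point $z\in\Rn$ and $0<c\le\alpha-|z|$ with the following property. Whenever $|x_0-x_j-z|<c$, we have $\zeta\cdot\psi(x)\ge0$; if in addition $|x_i-x_j|<c$ for all $i\ge1$, then $\zeta\cdot\psi(x)\ge1$. An example, for every $\alpha$, is the gradient of $e^{-d(x)^2}$ in $(x_1,\dots,x_m)$.

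\begin{theorem}\label{thm1}
Let $1<p_1,\dots,p_m<\infty$, $0<p<\infty$, $\alpha>0$ and $s=mn$. There is an integer $\kappa$, depending only on $n,m,p_1,\dots,p_m$, such that the following holds. If $\psi$ satisfies \eqref{size} and \eqref{smooth} with $\delta\ge\kappa$, then for $U=S_{\alpha,\psi}$ and arbitrary measures
$$
\cN\lesssim\cA+\cT .
$$
If $\psi$ is nondegenerate, then $\cN\approx\cA+\cT$.
\end{theorem}

For singular integrals, let $s>0$ and let $K$ be defined on $\{d>0\}$, with
\begin{equation}\label{CZ}
|\partial_{x_j}^\beta K(x)|\le A\,d(x)^{-s-|\beta|},\qquad |\beta|\le\kappa,\quad j=0,\dots,m.
\end{equation}
The classical case is $s=mn$. Fix a smooth nondecreasing $\chi$ that equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Put $K_\eta=K\,\chi(d/\eta)\,\chi(1/(\eta d))$ and
$$
T_\eta(\vec f)(x_0)=\int K_\eta(x_0,\dots,x_m)\prod_{i=1}^mf_i(x_i)\,d\sigma_i(x_i).
$$
The constants $\cN$ and $\cT$ are now suprema over $\eta>0$. Interchanging $(x_0,\sigma_0,p_0)$ with $(x_j,\sigma_j,p_j)$ gives the adjoint $T_\eta^{*j}$ and constants $\cA_j,\cT_j$. We set $T_\eta^{*0}=T_\eta$, $\cA_0=\cA$ and $\cT_0=\cT$.

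Adapting a definition from \cite{SSU}, we call $K$ \emph{strongly elliptic} if for all $i\neq j$ and every closed orthant $\mathcal O\subset\Rn$ there is a vector $\zeta$ such that
$$
\zeta\cdot K(x)\ge d(x)^{-s}\qquad\text{whenever } x_i-x_j\in\mathcal O .
$$
The model example is the vector of multilinear Riesz transforms of orders one and two. Its components are $P(\bar x)/|\bar x|^{s+\deg P}$, where $P$ runs over bases of the homogeneous harmonic polynomials of degrees one and two on $\mathbb R^{mn}$. Indeed, $|\bar x|^2-c|x_i-x_j|^2$ is harmonic in $\bar x$ for a suitable $c>0$, and the $\ell^1$ norm $|x_i-x_j|_1$ is linear on $\mathcal O$. For large $C$ we have
$$
1-c\,|x_i-x_j|^2/|\bar x|^2+C|x_i-x_j|_1/|\bar x|\ge1 .
$$

\begin{theorem}\label{thm2}
Let $1<p_0,\dots,p_m<\infty$ and $s>0$. There is an integer $\kappa$, depending only on $s,p_0,\dots,p_m$, such that for every $K$ satisfying \eqref{CZ} and arbitrary measures
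$$
\cN\lesssim\sum_{j=0}^m(\cA_j+\cT_j).
$$
If $K$ is strongly elliptic and no point is an atom of all of $\sigma_0,\dots,\sigma_m$, then the two sides are comparable.
\end{theorem}

In the range $p_i\le2\le p$ the conditions become scalar, and the Muckenhoupt condition can be dropped. The next result applies in particular to the first order multilinear Riesz kernel $\bar x/|\bar x|^{s+1}$.

\begin{corollary}\label{cor}
Let $1<p_0,\dots,p_m\le2$. Suppose that $K$ satisfies \eqref{CZ}, that $|K|\ge c\,d^{-s}$, and that no point is an atom of all the measures. Then $\cN$ is comparable to the best constant $\cT'$ such that, for all $j$, all $\eta$ and all cubes $Q_i$,
$$
\big\|T_\eta^{*j}\big((\one_{Q_i})_{i\ne j}\big)\big\|_{L^{p_j'}(\sigma_j)}\le\cT'\prod_{i\ne j}\sigma_i(Q_i)^{1/p_i}.
$$
\end{corollary}

Two limitations should be stated. First, our $\kappa$ is large, so the slowly decaying kernels allowed in \cite{BH} are not covered. Second, the first order Riesz kernel by itself is not strongly elliptic. Outside the range of Corollary \ref{cor}, we do not prove that \eqref{A} is necessary for it.

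The main obstacle in the proofs is that the coefficients of the paraproduct are products of averages taken with respect to different measures. Such a product need not be a martingale for any measure. We therefore bound the paraproduct, for \emph{arbitrary} coefficients, by their quadratic variation along stopping cubes (Proposition \ref{prop:var}). This estimate is proved in a weighted $L^2$ space, uniformly in the weight. A separation argument turns it into a pointwise bound (Proposition \ref{prop:point}), which serves for all exponents.

Several tools are borrowed. Random grids and good cubes come from \cite{NTV1}, and we use them for square functions as in \cite{MM,LL}. Higher order Taylor expansions were used in two-weight problems in \cite{RSW}. Separation as a link between weighted and vector-valued estimates goes back to Maurey and Rubio de Francia; see \cite[Ch.~VI]{GR}. The necessity of \eqref{A} uses a variant of the median method of \cite{LOR}.

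The paper is organized as follows. Section \ref{S2} fixes notation, collects consequences of \eqref{A}, and states the dyadic estimate, Theorem \ref{thm:key}, on which both main theorems depend. Section \ref{S3} contains the variational estimate. The proofs of Theorems \ref{thm:key}, \ref{thm1} and \ref{thm2} and of Corollary \ref{cor} are in Section \ref{S4}.

Constants implied by $\lesssim$ and $\approx$ may depend on $n,m,s,\alpha$, the exponents and the constants of the kernel. They never depend on the measures or on the truncation. All functions are real, and we write $\|f_i\|$ for $\|f_i\|_{L^{p_i}(\sigma_i)}$.

\section{Preliminaries}\label{S2}

Fix $q$ with $1<q<\min(2,p_1,\dots,p_m)$. In the case of singular integrals we also require $q<p_0$. Fix an integer $\tau\ge q'(s+2)$, and put
$$
\kappa=\tau+2,\qquad \epsilon=\frac1{4\tau(s+\kappa)} .
$$

\subsection{Dyadic grids and good cubes}
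For $\xi\in[0,1)^n$ and $k\ge0$, let $\sD_k$ consist of the standard dyadic cubes of side $2^{-k}$ translated by $\xi$. The parent of $Q$ is $\hat Q$. If $R\subset Q$, then $k(Q,R)=\log_2(\ell(Q)/\ell(R))$ is the \emph{depth} of $R$ in $Q$.

Averages $\langle f\rangle_Q$ are taken with respect to the measure to which $f$ is attached, and are zero on null cubes. Put
$$
E_kf=\sum_{Q\in\sD_k}\langle f\rangle_Q\one_Q,\qquad D_kf=E_kf-E_{k-1}f,\qquad Mf=\sup_kE_k|f|,
$$
with $E_{-1}=0$. For $J\in\sD_k$ let $\Delta_Jf=\one_JD_{k+1}f$. We use three classical inequalities, valid for every measure and every dyadic grid when $1<a,b<\infty$; see \cite{HNVW}.
\begin{itemize}
\item Doob: $\|Mf\|_a\lesssim\|f\|_a$.
\item Burkholder: $\|(\sum_k|D_kf|^2)^{1/2}\|_a\approx\|f\|_a$, also for Hilbert space valued $f$.
\item Stein: $\|(\sum_\iota|E_{k_\iota}f_\iota|^b)^{1/b}\|_a\lesssim\|(\sum_\iota|f_\iota|^b)^{1/b}\|_a$.
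\end{itemize}

Let $r$ be a large integer, to be fixed in Section \ref{S4}. A cube $J$ is \emph{good} if
$$
\dist(J,I^c)\ge2^{-\epsilon k(I,J)}\ell(I)\qquad\text{for all ancestors $I$ with }k(I,J)\ge r,
$$
and \emph{bad} otherwise. Choose $\xi$ uniformly at random. Conditionally on $\xi$ modulo $2^{-l}$, a given $J\in\sD_l$ is uniformly distributed in each of its ancestors. Hence
\begin{equation}\label{bad}
\mathbb P(J\text{ is bad}\mid \xi\bmod 2^{-l})\lesssim\sum_{k\ge r}2^{-\epsilon k}\lesssim2^{-\epsilon r}.
\end{equation}
Apart from \eqref{bad} and its consequence \eqref{badp}, constants may depend on $r$.

Fix $Q_0\in\sD_0$ and $k_0\ge0$, and let $\sQ$ be the finite family of subcubes of $Q_0$ of depth at most $k_0$. No estimate will depend on $k_0$. A \emph{subtree} is any $\cS\subset\sQ$ containing $Q_0$. We write $\cS(Q)$ for the smallest member of $\cS$ containing $Q$, and we call $\{Q:\cS(Q)=P\}$ the \emph{corona} of $P$. For $S\in\cS$, $S^\up$ is the smallest member of $\cS$ strictly containing $S$, and $\ch_\cS(S)=\{S'\in\cS:S'^\up=S\}$. Quantities indexed by $Q_0^\up$ or $\hat Q_0$ are zero.

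\subsection{Multiple weight estimates}
Let $\varrho>0$, and let $\Phi\ge0$ be a function of $\vec y=(y_1,\dots,y_m)$. Put
$$
\cM_\varrho\Phi(x)=\int\frac{\varrho}{(\varrho+d(x,\vec y))^{s+1}}\,\Phi(\vec y)\,d\sigma_1(y_1)\cdots d\sigma_m(y_m).
$$
We write $\cM_\varrho(h_1,\dots,h_m)$ when $\Phi=h_1\otimes\dots\otimes h_m$. In the same way, we let $\psi_t$ and $T_\eta$ act on functions of $\vec y$.

\begin{lemma}\label{lem:M}
For every $j$, all $\varrho_l>0$ and all nonnegative functions $g_l$ and $h_i$,
$$
\Big\|\Big(\sum_l\cM_{\varrho_l}(h_1,\dots,g_l,\dots,h_m)^2\Big)^{1/2}\Big\|_{L^p(w)}\lesssim\cA\Big\|\Big(\sum_lg_l^2\Big)^{1/2}\Big\|_{L^{p_j}(\sigma_j)}\prod_{i\ne j}\|h_i\|,
$$
where $g_l$ stands in the $j$th place.
\end{lemma}

\begin{proof}
We have
$$
\cM_\varrho(\vec h)(x)\lesssim\sum_{t\ge0}2^{-t}(2^t\varrho)^{-s}\prod_i\int_{B(x,2^t\varrho)}h_i\,d\sigma_i .
$$
There are $3^n$ dyadic grids such that every ball lies in a cube of one of them, whose side is comparable to the radius and depends only on it. Fix $t$ and one of these grids, and let $\ell_l\approx2^t\varrho_l$ be the corresponding sides. Apply \eqref{A} with
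$$
a^j_Q=\Big(\sum_{l:\,\ell_l=\ell(Q)}\langle g_l\rangle_Q^2\Big)^{1/2},\qquad a^i_Q=\langle h_i\rangle_Q\quad(i\ne j),
$$
and then the inequalities of Stein and Doob. The factor $2^{-t}$ allows us to sum over $t$, also when $p<1$.
\end{proof}

Call $G\in\sQ$ a \emph{record cube} if $\rho(G)\ell(G)^{-\tau}\ge\rho(Q)\ell(Q)^{-\tau}$ for all $Q\in\sQ$ containing $G$. The record cubes form a subtree $\cG$. Put $k_Q=k(\cG(Q),Q)$. The maximum of $\rho\,\ell^{-\tau}$ over the cubes containing $Q$ is attained at $\cG(Q)$. Thus
\begin{equation}\label{rec}
\rho(Q)\le2^{-\tau k_Q}\rho(\cG(Q)),\qquad \rho(I)\le2^{\tau k(I,G)}\rho(G)\quad\text{if }I\supset G\in\cG .
\end{equation}
Away from the record cubes, the Muckenhoupt condition improves itself.

\begin{lemma}\label{lem:rec}
For families indexed by $\sQ$, inequality \eqref{A} holds with $2^{k_Q}\rho(Q)$ in place of $\rho(Q)$ and $C\cA$ in place of $\cA$.
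\end{lemma}

\begin{proof}
Fix $k\ge0$. For $G\in\cG$, let $h^i_G=\sum|a^i_Q|\one_Q$, where the sum is over the disjoint cubes $Q$ with $\cG(Q)=G$ and $k_Q=k$. Put $\tilde a^i_G=\langle(h^i_G)^q\rangle_G^{1/q}$. Since $q<\min(2,p_i)$, the inequalities of Stein and Doob give
$$
\|\tilde a^j\|_{j,2}\lesssim\|a^j\|_{j,2},\qquad \|\tilde a^i\|_{i,\infty}\lesssim\|a^i\|_{i,\infty}.
$$
Let $Q$ be one of these cubes, with $\rho(Q)>0$. Then $|a^i_Q|\le\tilde a^i_G(\sigma_i(G)/\sigma_i(Q))^{1/q}$, and $\prod_i\sigma_i(Q)/\sigma_i(G)\le2^{-\tau k}$ by \eqref{rec}. Therefore
$$
\rho(Q)\prod_i|a^i_Q|\le2^{sk}\Big(\prod_i\frac{\sigma_i(Q)}{\sigma_i(G)}\Big)^{1/q'}\rho(G)\prod_i\tilde a^i_G\le4^{-k}\rho(G)\prod_i\tilde a^i_G .
$$
Apply \eqref{A} to the families $\tilde a^i$, and sum over $k$.
\end{proof}

\subsection{Localized operators}
From now on, $U$ is either $S_{\alpha,\psi}$ or a scalar component $T$ of one truncation $T_\eta$. The kernel $K_\eta$ satisfies \eqref{CZ} uniformly in $\eta$. For $Q\in\sD_k$, let $\mathcal J(Q)$ be the family of good cubes of depth $r$ in $Q$. We define the part $U_Q$ of $U$ as follows.
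\begin{itemize}
\item If $U=T$, then $U_Q\Phi=\Delta^*_QT\Phi$. Here $\Delta_Q^*=\sum_{J\in\mathcal J(Q)}\Delta_J$, formed with the measure $w$.
\item If $U=S_{\alpha,\psi}$, then $U_Q\Phi(x)=0$ unless $x$ lies in a cube of $\mathcal J(Q)$. In that case $U_Q\Phi(x)$ is the restriction of $\psi_t(\Phi)(y)$ to
$$
\Gamma_\alpha(x)\cap\{2^{-k-r-1}<t\le2^{-k-r}\},
$$
regarded as an element of $L^2(dy\,dt/t^{n+1})$.
\end{itemize}
For any finite collection $(\Phi_\iota)$,
\begin{equation}\label{U2}
\Big\|\Big(\sum_\iota\sum_{R\in\sQ}|U_R\Phi_\iota|^2\Big)^{1/2}\Big\|_{L^p(w)}\lesssim\Big\|\Big(\sum_\iota|U\Phi_\iota|^2\Big)^{1/2}\Big\|_{L^p(w)} .
\end{equation}
This is Burkholder's inequality in the first case, and is trivial in the second. The following estimate is the core of the paper. It will be proved in Section \ref{S4}.

\begin{theorem}\label{thm:key}
For bounded, compactly supported $f_1,\dots,f_m$,
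$$
\Big\|\Big(\sum_k\sum_{Q\in\sQ\cap\sD_k}|U_Q(E_kf_1,\dots,E_kf_m)|^2\Big)^{1/2}\Big\|_{L^p(w)}\lesssim(\cA+\cT)\prod_{i=1}^m\|f_i\|.
$$
\end{theorem}

We write $I^m$ for the Cartesian power of a cube $I$.

\begin{lemma}\label{lem:far}
Let $R\subset I$, $k=k(I,R)$ and $\varrho=2^{-\epsilon k}\ell(I)$. If $\Phi$ vanishes on $I^m$, then
$$
|U_R\Phi|\lesssim2^{-(1-\epsilon)k}\,\cM_\varrho|\Phi|\;\one_R .
$$
For the square function, the factor $2^{-(1-\epsilon)k}$ may be raised to the power $\kappa$.
\end{lemma}

\begin{proof}
Let $x,x'\in J\in\mathcal J(R)$ and $\vec y\notin I^m$. By goodness, $d(x,\vec y)\gtrsim\varrho\ge\ell(R)$, and likewise for $x'$. So $d(x',\vec y)\approx\varrho+d(x,\vec y)$. For $U=T$ we obtain
$$
|\Delta_JT\Phi(x)|\lesssim\ell(J)\sup_J|\nabla T\Phi|\lesssim\frac{\ell(R)}{\varrho}\cM_\varrho|\Phi|(x).
$$
For the square function, \eqref{size} shows that the kernel of $U_R$ has norm at most $C\ell(R)^\kappa(\ell(R)+d(x,\vec y))^{-s-\kappa}$.
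\end{proof}

A \emph{vector} is a family $h=(h_R)_{R\in\sQ}$ of bounded functions, where $h_R$ is supported in $R$ and takes values in the same space as $U_R\Phi$. Put $|h|=(\sum_R|h_R|^2)^{1/2}$. The operator $\pP_Q$ keeps the coordinates $R\subset Q$ and sets the others equal to zero. The vectors that matter are
$$
X_Q=\pP_Q\big(U_R\one_{Q^m}\big)_R,\qquad F_I=\pP_IX_{\hat I}-X_I=\pP_I\big(U_R\one_{\hat I^m\setminus I^m}\big)_R\quad(I\neq Q_0).
$$
Since $\cM_\varrho\one_{\hat I^m}\lesssim(\ell(I)/\varrho)^s\rho(\hat I)$ and $\epsilon(s+1)\le1/2$, Lemma \ref{lem:far} gives
\begin{equation}\label{F}
|\pP_RF_I|\lesssim2^{-k(I,R)/2}\rho(\hat I)\one_R,\qquad R\subset I .
\end{equation}

For $U=T$, let $V$ be the space of polynomials on $\Rn$ of degree less than $\kappa$, modulo constants. We identify $v\in V$ with the vector $(\Delta^*_Rv)_R$. For the square function, let $V=\{0\}$. Put $N=\dim V$, and give $V$ the Euclidean norms $\|v\|_Q=\ell(Q)(|Q|^{-1}\int_Q|\nabla v|^2dx)^{1/2}$. By the equivalence of norms on $V$, for $R\subset Q$ we have
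\begin{equation}\label{V}
2^{-\kappa k(Q,R)}\|v\|_Q\lesssim\|v\|_R\lesssim2^{-k(Q,R)}\|v\|_Q,\qquad|\pP_Rv|\lesssim\|v\|_R\one_R .
\end{equation}

\begin{lemma}\label{lem:taylor}
For $R\subset I\ne Q_0$ there is $v_{I,R}\in V$ with $\|v_{I,R}\|_R\lesssim\rho(\hat I)$ and
$$
|\pP_{R'}(F_I-v_{I,R})|\lesssim2^{-\tau k(I,R)-k(I,R')/4}\rho(\hat I)\one_{R'}\qquad\text{for all }R'\subset R .
$$
\end{lemma}

\begin{proof}
For the square function, Lemma \ref{lem:far} gives \eqref{F} with the factor $2^{-(\kappa-1)k(I,R)}$, because $\epsilon(s+\kappa)\le1$. So $v_{I,R}=0$ will do.

Let $U=T$, $k=k(I,R)$ and $h=T\one_{\hat I^m\setminus I^m}$. Suppose first that $\dist(R,I^c)\ge2^{-k/(s+\kappa)}\ell(I)$. By \eqref{CZ},
$$
\ell(R)^i|\nabla^ih|\lesssim2^{k(1-i)}\rho(\hat I)\quad\text{on }R,\qquad1\le i\le\kappa .
$$
Let $v_{I,R}$ be the Taylor polynomial of $h$ of degree $\kappa-1$ at the centre of $R$. Then $\|v_{I,R}\|_R\lesssim\rho(\hat I)$, and $\ell(R)|\nabla(h-v_{I,R})|\lesssim2^{-k(\tau+1)}\rho(\hat I)$ on $R$. This gives the estimate.

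Otherwise take $v_{I,R}=0$. Suppose that $R''\subset R$ has depth $l$ in $I$ and that $\mathcal J(R'')$ is not empty. Goodness forces $2^{-\epsilon l}\lesssim2^{-k/(s+\kappa)}$, that is, $2^{-l/4}\lesssim2^{-\tau k}$. By \eqref{F}, the coordinate of $F_I$ at $R''$ is at most $C2^{-\tau k-l/4}\rho(\hat I)\one_{R''}$. Sum over $R''\subset R'$.
\end{proof}

\section{A variational estimate for testing functions}\label{S3}

Fix a bounded function $u\ge0$. Put $\omega(Q)=\int_Qu\,dw$, and give vectors the norm $\|h\|^2=\int|h|^2u\,dw$. After identifying vectors at distance zero and completing, we obtain a Hilbert space. The $\pP_Q$ are orthogonal projections in it, with orthogonal ranges for disjoint cubes.

Let $\mu:\sQ\to[0,\infty)$ be superadditive, that is, $\mu(Q)\ge\sum_{\hat I=Q}\mu(I)$. Assume that
\begin{equation}\label{mu}
\|X_Q\|^2+4^{k_Q}\rho(Q)^2\omega(Q)\le\mu(Q),\qquad Q\in\sQ .
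\end{equation}
Let $(\phi_Q)_{Q\in\sQ}$ be arbitrary real numbers. For a subtree $\cS$ and vectors $Z_S$, define
$$
\Pi_\cS Z=\sum_{S\in\cS}(\phi_S-\phi_{S^\up})Z_S,\qquad \cV^2=\max_\cS\sum_{S\in\cS}|\phi_S-\phi_{S^\up}|^2\mu(S).
$$

\begin{prop}\label{prop:var}
We have $\|\Pi_\sQ X\|\lesssim\cV$, uniformly in $u$, $\mu$ and $\phi$.
\end{prop}

We shall pass from $\sQ$ to smaller and smaller subtrees, ending with $\{Q_0\}$. Lemma \ref{lem:thin} estimates the cost of one such step. The number of steps is controlled by $\dim V$.

Fix a unit vector $g$, and put
$$
\beta=\frac1{32\kappa},\qquad\nu=\frac\beta4\Big(\frac\beta2\Big)^N .
$$
Let $\pP_{G,k}$ be the sum of the $\pP_R$ over the cubes $R$ of depth $k$ in $G$. Define
$$
[h]_G=\max_{k\ge0}2^{\nu k}\|\pP_{G,k}h\|,\qquad B_G^2=\sum_{R\subset G}2^{-\nu k(G,R)}\int|g_R|^2u\,dw .
$$
Grouping coordinates by depth and using the Cauchy--Schwarz inequality, we get
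\begin{equation}\label{bessel}
|\langle\pP_Gh,g\rangle|\lesssim[h]_GB_G,\qquad\sum_{G\in\sQ}B_G^2\lesssim1 .
\end{equation}

\begin{lemma}\label{lem:thin}
Let $\cS'\subset\cS$ be subtrees. For $S\in\cS$, let $\pL_S\le\pP_S$ be an orthogonal projection, let $\pQ_S=\pP_S-\pL_S$, and let $Z_S=\pQ_SZ_S$ be a vector with $\|Z_S\|^2\lesssim\mu(S)$. Suppose that for every $S\in\cS\setminus\cS'$
\begin{equation}\label{H}
\sum_{S_1\in\ch_\cS(S)}(\pQ_{S_1}Z_S-Z_{S_1})=\sum_{G:\,\cS(G)=S}H_G ,
\end{equation}
where $H_G=\pP_GH_G$ and $[H_G]_G\le\delta_G\,\mu(G)^{1/2}$. Suppose also that $\sum\delta_G\lesssim1$ along every nested family of these cubes $G$ that lies in one corona of $\cS'$. Then
$$
|\langle\Pi_\cS Z-\Pi_{\cS'}Z,g\rangle|\lesssim\cV\Big(1+\sum_{S\in\cS}\|\pL_Sg\|^2\Big)^{1/2}.
$$
\end{lemma}

\begin{proof}
Below, $S_1$ runs over $\ch_\cS(S)$ and $G$ runs over the cubes with $\cS(G)=S$. Summation by parts gives
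$$
\Pi_\cS Z-\Pi_{\cS'}Z=\sum_{S\in\cS\setminus\cS'}(\phi_S-\phi_{\cS'(S)})\Big(Z_S-\sum_{S_1}Z_{S_1}\Big).
$$
The last bracket equals $O_S+\sum_GH_G$, where $O_S=Z_S-\sum_{S_1}\pQ_{S_1}Z_S$. Put
\begin{align*}
c_S&=\|O_S\|^2+\sum_G\delta_G\,\mu(G),\\
c'_S&=\Big\|\Big(\pP_S-\sum_{S_1}\pP_{S_1}\Big)g\Big\|^2+\sum_{S_1}\|\pL_{S_1}g\|^2+\sum_GB_G^2 .
\end{align*}
The vector $O_S$ lies in the range of the projection $\pP_S-\sum_{S_1}\pQ_{S_1}$, and $\delta_G\lesssim1$. By \eqref{bessel},
$$
\Big|\Big\langle O_S+\sum_GH_G,g\Big\rangle\Big|\lesssim(c_Sc_S')^{1/2},\qquad\sum_Sc_S'\lesssim1+\sum_S\|\pL_Sg\|^2 .
$$
It therefore suffices to prove
\begin{equation}\label{carl2}
\sum_{S\in\cS\setminus\cS'}|\phi_S-\phi_{\cS'(S)}|^2c_S\lesssim\cV^2 .
\end{equation}

We first show that, for $R\in\cS\setminus\cS'$,
\begin{equation}\label{carl}
\sum_{S\subset R,\ \cS'(S)=\cS'(R)}c_S\lesssim\mu(R).
\end{equation}
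By superadditivity, $\mu(G)=\sum_{J\subset G}\mu_J$ for some numbers $\mu_J\ge0$. Changing the order of summation and using the hypothesis on $\delta_G$, we see that the terms $\delta_G\mu(G)$ contribute at most $C\mu(R)$. Next, by \eqref{H} and Pythagoras' theorem,
\begin{align*}
\|O_S\|^2&=\|Z_S\|^2-\Big\|\sum_{S_1}Z_{S_1}+\sum_GH_G\Big\|^2\\
&\le\|Z_S\|^2-\sum_{S_1}\|Z_{S_1}\|^2+2\sum_G\Big|\Big\langle H_G,\sum_{S_1}Z_{S_1}\Big\rangle\Big| .
\end{align*}
Each $S_1$ is contained in $G$ or disjoint from it. So the last inner product is at most
$$
\|H_G\|\Big(\sum_{S_1\subset G}\|Z_{S_1}\|^2\Big)^{1/2}\lesssim\delta_G\,\mu(G).
$$
The remaining terms telescope to at most $\|Z_R\|^2$. This proves \eqref{carl}.

In the corona of each $P\in\cS'$, select the maximal cubes $R\in\cS$ with $\phi_R\ne\phi_P$. Below a selected cube $R$, and within the same corona, select the maximal $R'\in\cS$ with $|\phi_{R'}-\phi_P|>2|\phi_R-\phi_P|$, and continue. The selected cubes and $\cS'$ form a subtree $\cS''$. With parents taken in $\cS''$, every selected $R$ satisfies
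$$
|\phi_R-\phi_P|\le2|\phi_R-\phi_{R^\up}|.
$$
If $S\in\cS$ lies in the corona of $P$ and $\phi_S\ne\phi_P$, then $R=\cS''(S)$ is selected and $|\phi_S-\phi_P|\le2|\phi_R-\phi_P|$. By \eqref{carl}, the left side of \eqref{carl2} is at most $C\sum_{R\in\cS''}|\phi_R-\phi_{R^\up}|^2\mu(R)\le C\cV^2$.
\end{proof}

For $Q\in\sQ$, choose a basis $e_1^Q,\dots,e_N^Q$ of $V$ that is orthonormal for $\|\cdot\|_Q$ and for which the vectors $\pP_Qe_i^Q$ are mutually orthogonal. Order it so that $\lambda_i(Q)=\|\pP_Qe^Q_i\|^2$ is nonincreasing in $i$, and put $\lambda_{N+1}(Q)=0$. By \eqref{V},
$$
\lambda_i(Q)=C_0\,\theta_i(Q)\,\omega(Q),\qquad0\le\theta_i(Q)\le1,
$$
with a fixed constant $C_0$. We take $\theta_i(Q)=0$ if $\omega(Q)=0$. For $0\le j\le N$, let $\pL_Q^j$ be the orthogonal projection onto the span of the vectors $\pP_Qe_i^Q$ with $i\le j$.

\begin{lemma}\label{lem:proj}
Let $0\le j\le N$, $t\ge0$ and $b>0$. Let $\cF$ be a family of disjoint subcubes of $G$. For $S\in\cF$, let $j\le j_S\le N$, and let $v_S\in V$ satisfy
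$$
\|v_S\|_S\le2^{\tau t}b,\qquad\|\pP_Sv_S\|\le2^{-(t+k(G,S))/4}\,b\,\omega(S)^{1/2}.
$$
Then
$$
\Big[\sum_{S\in\cF}(\pP_S-\pL_S^{j_S})v_S\Big]_G\lesssim2^{-t/8}\,\theta_{j+1}(G)^{\beta/2}\,b\,\omega(G)^{1/2}.
$$
\end{lemma}

\begin{proof}
Let $S$ have depth $k$ in $G$. For $v$ in the span of $e^G_{j+1},\dots,e_N^G$, \eqref{V} gives
$$
\|\pP_Sv\|^2\lesssim4^{\kappa k}\|v\|_S^2\sum_{i>j}\|\pP_Se_i^G\|^2 .
$$
This span has codimension $j$. By the min-max principle and summation over $S$,
\begin{equation}\label{minmax}
\sum_{S:\,k(G,S)=k}\lambda_{j+1}(S)\lesssim4^{\kappa k}\lambda_{j+1}(G).
\end{equation}

We have $(\pP_S-\pL^{j_S}_S)v_S=\pP_Sv_S'$, where $v'_S$ is the component of $v_S$ in the span of the $e_i^S$ with $i>j_S$. Thus
$$
\|v_S'\|_S\le\|v_S\|_S,\qquad\|\pP_Sv_S'\|\le\min\big(\lambda_{j+1}(S)^{1/2}\|v_S\|_S,\ \|\pP_Sv_S\|\big).
$$
Let $h_k$ be the sum of the $\pP_Sv_S'$ over the cubes $S\in\cF$ of depth $k$. By \eqref{minmax}, the hypotheses and \eqref{V}, for every $l\ge0$,
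$$
\|\pP_{G,l}h_k\|\lesssim b\,\omega(G)^{1/2}\min\Big(2^{\kappa(k+t)}\theta_{j+1}(G)^{1/2},\ 2^{-(k+t)/4},\ 2^{\kappa(k+t)}2^{-l}\Big).
$$
Take the geometric mean of the three bounds with weights $\beta$, $1-2\beta$ and $\beta$. Since $2\beta\kappa-(1-2\beta)/4\le-1/8$, the minimum is at most $2^{-(k+t)/8}\theta_{j+1}(G)^{\beta/2}2^{-\beta l}$. Now sum over $k$, and recall that $\nu\le\beta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:var}]
We estimate $\langle\Pi_\sQ X,g\rangle$ in four steps.

\medskip
\noindent\emph{Step 1: reduction to record cubes.}
Apply Lemma \ref{lem:thin} with $\cS=\sQ$, $\cS'=\cG$, $\pL_Q=0$ and $Z=X$. Here $H_Q=\sum_{\hat I=Q}F_I$. By \eqref{F} and \eqref{mu},
$$
[H_Q]_Q\lesssim\rho(Q)\omega(Q)^{1/2}\le2^{-k_Q}\mu(Q)^{1/2}.
$$
The numbers $2^{-k_Q}$ have sum at most $2$ along a nested family in one corona of $\cG$. Hence $|\langle\Pi_\sQ X-\Pi_\cG X,g\rangle|\lesssim\cV$.

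\medskip
\noindent\emph{Step 2: polynomial approximation.}
For $G\in\cG$, put
$$
v_G=\sum_{G\subset I\ne Q_0}v_{I,G},\qquad Y_G=\pP_G(X_{Q_0}-v_G).
$$
Since $X_G=\pP_G(X_{Q_0}-\sum_{G\subset I\ne Q_0}F_I)$, Lemma \ref{lem:taylor} and \eqref{rec} give
$$
|\pP_R(Y_G-X_G)|\lesssim2^{-k(G,R)/4}\rho(G)\one_R,\qquad R\subset G .
$$
So $[Y_G-X_G]_G\lesssim\mu(G)^{1/2}$ and $\|Y_G\|^2\lesssim\mu(G)$. By \eqref{bessel}, $|\langle\Pi_\cG X-\Pi_\cG Y,g\rangle|\lesssim\cV$.

We also need to control the increments of $v_G$. For $G'\in\ch_\cG(G)$, write $v_{G'}-v_G=\sum_{t\ge0}v^t_{G'}$, where
$$
v^0_{G'}=\sum_{G'\subset I\subsetneq G}v_{I,G'},\qquad v^t_{G'}=v_{I,G'}-v_{I,G}\quad\text{if }G\subset I\ne Q_0,\ k(I,G)=t-1,
$$
and the remaining terms are zero. Then, for $R\subset G'$,
\begin{equation}\label{incr}
\|v^t_{G'}\|_{G'}\lesssim2^{\tau t}\rho(G),\qquad|\pP_Rv^t_{G'}|\lesssim2^{-(t+k(G,R))/4}\rho(G)\one_R .
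\end{equation}
For $t\ge1$, this follows from Lemma \ref{lem:taylor}, applied with $G$ and with $G'$, and from $\rho(\hat I)\le2^{\tau t}\rho(G)$. For $t=0$, note that $\cG(\hat I)=G$ in each term, so that $\rho(\hat I)\le2^{-\tau k(G,\hat I)}\rho(G)$. Moreover $|\pP_Rv_{I,G'}|\lesssim2^{-k(I,R)/4}\rho(\hat I)$ by \eqref{F} and Lemma \ref{lem:taylor}. Summing over $I$ gives \eqref{incr}.

\medskip
\noindent\emph{Step 3: choice of stopping cubes.}
Let $G\in\cG\setminus\{Q_0\}$ and $1\le j\le N$. We say that $G$ has a \emph{gap} at $j$ if $\theta_{j+1}(G)\le\theta_j(G)^{2/\beta}$. Put $\pi_j(G)=\theta_j(G)^\nu$ in that case, and $\pi_j(G)=0$ otherwise. There is always a gap at $N$. If $i\ge j$ is the first index with a gap, then $\theta_j\le\theta_i^{(\beta/2)^N}$. Hence
\begin{equation}\label{gap}
\theta_j(G)^{\beta/4}\le\sum_{i\ge j}\pi_i(G).
\end{equation}

Let $\Sigma_j(G)$ be the sum of $\pi_j$ over the cubes of $\cG\setminus\{Q_0\}$ that contain $G$. Choose $\vartheta\in[0,1)$ uniformly at random. Give $G$ the \emph{mark} $j$ if
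$$
\big(\Sigma_j(G)-\pi_j(G),\ \Sigma_j(G)\big]\cap(\vartheta+\mathbb Z)\ne\emptyset .
$$
This has probability $\pi_j(G)$. Along consecutive nested cubes of $\cG$ without the mark $j$, the sum of $\pi_j$ is at most $1$.

Let $j(G)$ be the largest mark of $G$, or $0$ if it has none. Put $\pL_G=\pL_G^{j(G)}$, $\pL_{Q_0}=0$ and
$$
\cS_j=\{Q_0\}\cup\{G\in\cG\setminus\{Q_0\}:j(G)\ge j\}.
$$
Thus $\cG=\cS_0\supset\cS_1\supset\dots\supset\cS_{N+1}=\{Q_0\}$.

Suppose that $\theta_j(G)>0$, and let $h$ be a unit vector in the range of $\pL^j_G$. Then $h=\pP_Gv$ with $\|v\|_G\le\lambda_j(G)^{-1/2}$. By \eqref{V},
$$
\|\pP_{G,k}h\|\lesssim\min\big(1,2^{-k}\theta_j(G)^{-1/2}\big)\le2^{-\nu k}\theta_j(G)^{-\nu/2}.
$$
So \eqref{bessel} gives $\pi_j(G)\|\pL_G^jg\|^2\lesssim B_G^2$. The expectation of $\sum_G\|\pL_Gg\|^2$ is therefore bounded, and we can fix $\vartheta$ so that
\begin{equation}\label{dump}
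\sum_{G\in\cG}\|\pL_Gg\|^2\lesssim1 .
\end{equation}
Put $\pQ_G=\pP_G-\pL_G$ and $Z_G=\pQ_GY_G$. By \eqref{dump} and the Cauchy--Schwarz inequality, $|\langle\Pi_\cG Y-\Pi_\cG Z,g\rangle|\lesssim\cV$.

\medskip
\noindent\emph{Step 4: from $\cS_j$ to $\cS_{j+1}$.}
Let $0\le j\le N$ and $S\in\cS_j\setminus\cS_{j+1}$, so that $j(S)=j$. For $S_1\in\ch_{\cS_j}(S)$,
$$
\pQ_{S_1}Z_S-Z_{S_1}=\pQ_{S_1}(v_{S_1}-v_S)-\pQ_{S_1}\pL_SY_S .
$$
Write $v_{S_1}-v_S$ as the sum of the increments $v_{G'}-v_G$ along the record cubes from $S$ to $S_1$. This gives \eqref{H}, with $H_G=0$ for $G\notin\cG$ and
$$
H_G=\sum_{S_1\subset G}\pQ_{S_1}(v_{G'}-v_G)-\one_{\{G=S\}}\sum_{S_1}\pQ_{S_1}\pL_SY_S
$$
for $G\in\cG$ with $\cS_j(G)=S$. In the first sum, $G'$ is the member of $\ch_\cG(G)$ that contains $S_1$.

We have $j(S_1)\ge j$. By \eqref{incr} and \eqref{V}, Lemma \ref{lem:proj} applies for each $t$ with $b=C\rho(G)$. So the first sum has $[\,\cdot\,]_G$ at most $C\theta_{j+1}(G)^{\beta/2}\mu(G)^{1/2}$.

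The second sum vanishes if $j=0$. If $j\ge1$, then $S$ has the mark $j$, so $\theta_j(S)>0$ and $S$ has a gap at $j$. We can write $\pL_SY_S=\pP_Sv$ with
$$
\|v\|_S^2\lesssim\frac{\mu(S)}{\theta_j(S)\,\omega(S)} .
$$
Apply Lemma \ref{lem:proj} with $t=0$ and $b=C\|v\|_S$. In view of the gap, the second sum has $[\,\cdot\,]_S$ at most
$$
C\,\theta_{j+1}(S)^{\beta/2}\theta_j(S)^{-1/2}\mu(S)^{1/2}\le C\,\theta_{j+1}(S)^{\beta/4}\mu(S)^{1/2}.
$$

We may thus take $\delta_G=C\theta_{j+1}(G)^{\beta/4}$ for $G\in\cG$, and $\delta_G=0$ otherwise. In a corona of $\cS_{j+1}$, no cube below the top has a mark $i\ge j+1$. By \eqref{gap}, the sum of $\delta_G$ along a nested family of such cubes is at most $CN$. Lemma \ref{lem:thin} and \eqref{dump} now give
$$
|\langle\Pi_{\cS_j}Z-\Pi_{\cS_{j+1}}Z,g\rangle|\lesssim\cV .
$$
Finally, $\|\Pi_{\cS_{N+1}}Z\|=|\phi_{Q_0}|\,\|Z_{Q_0}\|\lesssim\cV$. Adding the estimates of the four steps gives $|\langle\Pi_\sQ X,g\rangle|\lesssim\cV$.
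\end{proof}

\section{Proof of main results}\label{S4}

Fix bounded, compactly supported $f_1,\dots,f_m$. For $Q\in\sQ$, put
$$
\phi_Q=\prod_{i=1}^m\langle f_i\rangle_Q,\qquad b_Q^i=\max_{P\in\sQ,\,P\supset Q}\langle|f_i|\rangle_P .
$$
Then $\|b^i\|_{i,\infty}\lesssim\|f_i\|$ by Doob's inequality.

\begin{prop}\label{prop:point}
There are families $a^1,\dots,a^m$ indexed by $\sQ$, with $\|a^j\|_{j,2}\lesssim\|f_j\|$, such that $w$-almost everywhere
$$
|\Pi_\sQ X|^2\lesssim\sum_{j=1}^m\sum_{Q\in\sQ}|a^j_Q|^2\prod_{i\ne j}(b_Q^i)^2\,\Big(|X_Q|^2+4^{k_Q}\rho(Q)^2\one_Q\Big).
$$
\end{prop}

\begin{proof}
Let $W_Q$ be the function in the last bracket. A \emph{configuration} $c$ consists of a subtree $\cS$ and, for each $S\in\cS$, a family $\cF_S$ of disjoint subcubes of $S$. There are finitely many configurations. Put
$$
W^c=\sum_{S\in\cS}|\phi_S-\phi_{S^\up}|^2\sum_{Q\in\cF_S}W_Q .
$$
Given a bounded $u\ge0$, let $\mu(S)$ be the maximum of $\sum_{Q\in\cF}\int W_Qu\,dw$ over all families $\cF$ of disjoint subcubes of $S$. Then $\mu$ is superadditive and satisfies \eqref{mu}. By Proposition \ref{prop:var}, there is a configuration $c$ with
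\begin{equation}\label{sep}
\int\big(CW^c-|\Pi_\sQ X|^2\big)u\,dw\ge0,
\end{equation}
where $C$ does not depend on $u$.

The convex hull of the functions $CW^c-|\Pi_\sQ X|^2$ is a compact subset of $L^1(Q_0,w)$. It must meet the closed cone of nonnegative functions. Otherwise the Hahn--Banach theorem would give a bounded $u\ge0$ for which \eqref{sep} fails for every $c$. So there is a probability distribution on configurations such that $|\Pi_\sQ X|^2\le C\,\mathbb EW^c$ almost everywhere.

For $Q\subset S$ we have
$$
|\phi_S-\phi_{S^\up}|\le\sum_j|\langle f_j\rangle_S-\langle f_j\rangle_{S^\up}|\prod_{i\ne j}b^i_Q .
$$
The pointwise bound follows, with
$$
|a^j_Q|^2=\mathbb E\sum_{S\in\cS:\,Q\in\cF_S}|\langle f_j\rangle_S-\langle f_j\rangle_{S^\up}|^2 .
$$

It remains to estimate $\|a^j\|_{j,2}$. For $P\in\cS$ let $h^c_P=\sum_{\cS(Q)=P}\Delta_Qf_j$. This function equals $\langle f_j\rangle_S-\langle f_j\rangle_P$ on each $S\in\ch_\cS(P)$. The cubes in $\cF_S$ are disjoint, so $\sigma_j$-almost everywhere
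$$
\sum_Q|a_Q^j|^2\one_Q\le|E_0f_j|^2+\mathbb E\sum_{P\in\cS}|h_P^c|^2 .
$$
Regard $(h^c_P)_{c,P}$ as a Hilbert space valued function. For each $c$, a cube $Q\in\sQ$ lies in exactly one corona. So the martingale difference of this function on $Q$ has norm $|\Delta_Qf_j|$. Burkholder's inequality gives $\|a^j\|_{j,2}\lesssim\|f_j\|$.
\end{proof}

In \eqref{T} all the coefficients are measured in $\ell^2$. The next lemma allows us to replace all but one of them by maximal averages.

\begin{lemma}\label{lem:test}
Let $\mathcal I\subset\{1,\dots,m\}$ be nonempty and let $l_0\ge0$. For each $Q\in\sQ$ and $i\in\mathcal I$, let $Q_i$ be a subcube of $Q$ of depth $l_0$, and let $a^i_Q$ be a number. For $i\notin\mathcal I$, put $Q_i=Q$ and $a_Q^i=b^i_Q$. Then
\begin{multline*}
\Big\|\Big(\sum_{Q\in\sQ}\sum_{R\subset Q}|U_R(a_Q^1\one_{Q_1},\dots,a_Q^m\one_{Q_m})|^2\Big)^{1/2}\Big\|_{L^p(w)}\\
\lesssim(\cA+\cT)\prod_{i\in\mathcal I}\Big\|\Big(\sum_Q|a_Q^i|^2\one_{Q_i}\Big)^{1/2}\Big\|_{L^{p_i}(\sigma_i)}\prod_{i\notin\mathcal I}\|f_i\| .
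\end{multline*}
\end{lemma}

\begin{proof}
For $i\notin\mathcal I$, let $\mathcal P_i$ be the subtree of principal cubes of $f_i$. Its members directly below $P$ are the maximal cubes on which the average of $|f_i|$ exceeds $2\langle|f_i|\rangle_P$. Then
$$
b_Q^i\le2\langle|f_i|\rangle_{\mathcal P_i(Q)},\qquad\sum_{P\in\mathcal P_i}\langle|f_i|\rangle_P^2\one_P\lesssim(Mf_i)^2 .
$$
For these $i$, put $R_i=\mathcal P_i(Q)$ and $c^i_Q=\langle|f_i|\rangle_{R_i}$. For $i\in\mathcal I$, put $R_i=Q_i$ and $c^i_Q=|a_Q^i|$. We may replace $a^i_Q$ by $c_Q^i$ on the left side. Write
$$
\bigotimes_ic_Q^i\one_{Q_i}=\bigotimes_ic^i_Q\one_{R_i}-\Phi_Q .
$$
The map $Q\mapsto(R_1,\dots,R_m)$ is injective, and $c^i_Q$ depends only on $R_i$. So the first terms are estimated by \eqref{U2}, \eqref{T} and Doob's inequality.

The function $\Phi_Q$ vanishes on $Q^m$. For $Q\in\sD_l$ we have $|\Phi_Q|\le\bigotimes_ih^i_l$, where
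$$
h_l^i=\sum_{Q\in\sQ\cap\sD_l}|a_Q^i|\one_{Q_i}\quad(i\in\mathcal I),\qquad h^i_l=Mf_i\quad(i\notin\mathcal I).
$$
By Lemma \ref{lem:far}, for every $k\ge0$,
$$
\sum_{Q\in\sQ\cap\sD_l}\ \sum_{R:\,k(Q,R)=k}|U_R\Phi_Q|^2\lesssim2^{-k}\cM_{2^{-l-\epsilon k}}(h^1_l,\dots,h^m_l)^2 .
$$
Choose $j\in\mathcal I$, and replace $h_l^i$ by $\sup_lh^i_l$ for $i\ne j$. Apply Lemma \ref{lem:M} to the sum over $l$, and then sum over $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Let $\Phi_l=\bigotimes_iE_lf_i$, with $\Phi_{-1}=0$. Then $\Phi_l-\Phi_{l-1}$ is a sum of $m$ tensor products. The $j$th of them has the factor $D_lf_j$, and its other factors are bounded by $Mf_i$. Let
$$
\Psi_l^j=Mf_1\otimes\dots\otimes|D_lf_j|\otimes\dots\otimes Mf_m .
$$
By Lemma \ref{lem:M} and the inequalities of Burkholder and Doob, for any radii $\varrho_l$,
\begin{equation}\label{Psi}
\Big\|\Big(\sum_l(\cM_{\varrho_l}\Psi_l^j)^2\Big)^{1/2}\Big\|_{L^p(w)}\lesssim\cA\prod_i\|f_i\| .
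\end{equation}

Let $Q\in\sQ\cap\sD_k$, and let $I_l\in\sD_l$ be the cube containing it. On $I_l^m$, the function $\Phi_l-\Phi_{l-1}$ equals the constant $\phi_{I_l}-\phi_{\hat I_l}$. Therefore
$$
U_Q\Phi_k=(\Pi_\sQ X)_Q+\sum_{l=0}^kU_Q\big((\Phi_l-\Phi_{l-1})\one_{(I_l^m)^c}\big).
$$
By Lemma \ref{lem:far}, the $l$th term of the sum is at most
$$
C2^{-(k-l)/2}\sum_j\cM_{2^{-l-\epsilon(k-l)}}\Psi_l^j\;\one_Q .
$$
We apply \eqref{Psi} for each fixed value of $k-l$ and sum over these values.

For $\Pi_\sQ X$ we use Proposition \ref{prop:point}. The terms with $|X_Q|^2$ are estimated by Lemma \ref{lem:test}, with $\mathcal I=\{j\}$ and $l_0=0$. The terms with $\rho(Q)^2$ are estimated by Lemma \ref{lem:rec}.
\end{proof}

For the necessity statements we use the Marcinkiewicz--Zygmund inequality
\begin{equation}\label{MZ}
\Big\|\Big(\sum_{k_1,\dots,k_m}|U(f^1_{k_1},\dots,f^m_{k_m})|^2\Big)^{1/2}\Big\|_{L^p(w)}\lesssim\cN\prod_i\Big\|\Big(\sum_k|f^i_k|^2\Big)^{1/2}\Big\|_{L^{p_i}(\sigma_i)} .
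\end{equation}
To see it, apply $U$ to the sums $\sum_k\varepsilon^i_kf^i_k$ with independent random signs, and use the Khintchine--Kahane inequalities. This works for $S_{\alpha,\psi}$ as well, since it is the norm of a Hilbert space valued multilinear operator. In particular, $\cT\lesssim\cN$.

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $r$ so that the probability in \eqref{bad} is at most $1/2$. A dilation of the measures multiplies $\cN$, $\cA$ and $\cT$ by the same factor. By this and monotone convergence, it suffices to estimate, on a set of diameter $1/2$, the part $S_0$ of $S_{\alpha,\psi}(\vec f)$ that comes from $2^{-k_0-r-1}<t\le2^{-r}$. Let
$$
S_\xi^2=\sum_{k\le k_0}\sum_{Q\in\sD_k}|U_Q(\vec f)|^2 .
$$
At each point, $S_\xi\le S_0$ and $\mathbb ES_\xi^2\ge S_0^2/2$. So $S_\xi\ge S_0/2$ with probability at least $1/3$, and $S_0^p\lesssim\mathbb ES_\xi^p$. It is thus enough to estimate $S_\xi$ for a fixed grid, on each of at most $2^n$ cubes $Q_0\in\sD_0$.

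For $Q\in\sD_k$, martingale convergence gives
$$
U_Q(\vec f)=U_Q\Phi_k+\sum_{l>k}U_Q(\Phi_l-\Phi_{l-1}).
$$
Theorem \ref{thm:key} takes care of the first terms. The function $D_lf_j$ has integral zero on each cube of $\sD_{l-1}$. Using \eqref{smooth} when $l-k$ is large, and \eqref{size} otherwise, we get
$$
|U_Q(\Phi_l-\Phi_{l-1})|\lesssim2^{-\gamma(l-k)}\sum_j\cM_{2^{-k}}\Psi_l^j\;\one_Q .
$$
Apply \eqref{Psi} for each fixed value of $l-k$, and sum. This proves $\cN\lesssim\cA+\cT$.

Now let $\psi$ be nondegenerate. It remains to prove $\cA\lesssim\cN$. Fix $j$, with the corresponding $\zeta,z,c$, and put $h_i=\sup_Q|a_Q^i|\one_Q$ for $i\ne j$. Let $c_Q$ be the centre of a cube $Q$, and consider
$$
\Omega_Q=\{(y,t):\ L\ell(Q)<t<2L\ell(Q),\ |y-c_Q-tz|<ct/2\},\qquad L=4\sqrt n/c .
$$
This set lies in $\Gamma_\alpha(x)$ for all $x\in Q$, and its measure for $dy\,dt/t^{n+1}$ is a positive constant. On $\Omega_Q$, nondegeneracy gives
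$$
\zeta\cdot\psi_t(h_1,\dots,\one_Q,\dots,h_m)(y)\gtrsim\rho(Q)\prod_{i\ne j}|a_Q^i| .
$$
Hence $\rho(Q)\prod_i|a^i_Q|\one_Q\lesssim S_{\alpha,\psi}(h_1,\dots,a_Q^j\one_Q,\dots,h_m)$. Now \eqref{A} follows from \eqref{MZ}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Assume that $\mathcal R=\sum_j(\cA_j+\cT_j)$ is finite. Let $T$ be a scalar component of $T_\eta$, let $\cN_T$ be its norm, and put
$$
\Lambda(f_0,\dots,f_m)=\int f_0\,T(f_1,\dots,f_m)\,dw .
$$
Since $|T(\vec f)|\le C_\eta\cM_1(|f_1|,\dots,|f_m|)$, Lemma \ref{lem:M} shows that $\cN_T<\infty$. Choose bounded, compactly supported $f_i$ of norm one with $|\Lambda(f_0,\dots,f_m)|\ge\cN_T/2$. After a dilation, which preserves \eqref{CZ}, their supports lie in a set of diameter $1/2$.

Let $f^{\rm bad}=\sum_{J\text{ bad}}\Delta_Jf$. By \eqref{bad}, $\mathbb E\|f^{\rm bad}\|_2^2\lesssim2^{-\epsilon r}\|f\|_2^2$. By Burkholder's inequality, the map $f\mapsto f^{\rm bad}$ is bounded on $L^a$ for $1<a<\infty$, uniformly in $\xi$ and $r$. Interpolation gives
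\begin{equation}\label{badp}
\mathbb E\|f_i^{\rm bad}\|\le C2^{-cr},
\end{equation}
with $C$ and $c>0$ independent of $r$ and of the measures. Fix $r$ large. Then there is a grid for which all $\|f_i^{\rm bad}\|$ are so small that removing the bad parts changes $\Lambda$ by at most $\cN_T/4$. Replace $f_i$ by $E_{l_1}(f_i-f_i^{\rm bad})$, with $l_1$ large. We may now assume that $\|f_i\|\le2$, that $f_i=E_{l_1}f_i$, that $\Delta_Jf_i=0$ for bad $J$, and that $|\Lambda(f_0,\dots,f_m)|\ge\cN_T/8$. All the $f_i$ are supported in the same $2^n$ cubes of $\sD_0$.

We have
$$
\Lambda(f_0,\dots,f_m)=\sum_{j=0}^m\sum_{l=0}^{l_1}\Lambda(E_lf_0,\dots,E_lf_{j-1},D_lf_j,E_{l-1}f_{j+1},\dots,E_{l-1}f_m).
$$
In a term with $l\le r$, each function is a combination of boundedly many indicators of disjoint cubes. By \eqref{T}, these terms are at most $C\cT$.

For the other terms put $l=k+r+1$. By symmetry it suffices to treat the case in which the difference $D_l$ falls on $f_0$, and each other function is $E_{k+r_i}f_i$ with a fixed $r_i\in\{r,r+1\}$. Since $D_lf_0=\sum_{Q\in\sD_k}\Delta_Q^*f_0$, the sum in question is
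$$
\sum_k\sum_{Q\in\sD_k}\int\Delta^*_Qf_0\cdot U_Q(E_{k+r_1}f_1,\dots,E_{k+r_m}f_m)\,dw .
$$
By the inequalities of Cauchy--Schwarz, H\"older and Burkholder, it is enough to prove, for each $Q_0$, that
\begin{equation}\label{last}
\Big\|\Big(\sum_k\sum_{Q\in\sQ\cap\sD_k}|U_Q(E_{k+r_1}f_1,\dots,E_{k+r_m}f_m)|^2\Big)^{1/2}\Big\|_{L^p(w)}\lesssim\cA+\cT .
\end{equation}

Write $E_{k+r_i}f_i=E_kf_i+h^i_k$. Then $|h_k^i|\le2Mf_i$ and $\|(\sum_k|h^i_k|^2)^{1/2}\|_{L^{p_i}(\sigma_i)}\lesssim1$. Expand the tensor product. The term containing only the $E_kf_i$ is estimated by Theorem \ref{thm:key}. In any other term, the factors $h_k^i$ occur for $i$ in a nonempty set $\mathcal I$.

The part of such a term outside $Q^m$ is estimated by Lemma \ref{lem:far}, with $R=I=Q$, and Lemma \ref{lem:M}. On $Q$, the function $E_kf_i$ is a constant of size at most $b_Q^i$, and $h_k^i$ is constant on the subcubes of depth $r+1$. So the part inside $Q^m$ is a sum of boundedly many expressions covered by Lemma \ref{lem:test}, with $l_0=r+1$. This proves \eqref{last}, and hence $\cN_T\lesssim\mathcal R$.

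For the converse, \eqref{MZ} gives $\cT_j\lesssim\cN$ for all $j$. By symmetry, it remains to prove $\cA\lesssim\cN$. Fix $j\geq1$, and let $h_i=\sup_Q|a^i_Q|\one_Q$ for $i\ne j$. Let $g_Q\ge0$ satisfy $\|(\sum_Qg_Q^2)^{1/2}\|_{L^{p_0}(w)}\le1$. For each $Q$ there are sets $A_Q,A'_Q\subset Q$ and a closed orthant $\mathcal O_Q$ with
$$
\int_{A_Q}g_Q\,dw\ge2^{-n}\int_Qg_Q\,dw,\qquad\sigma_j(A'_Q)\ge2^{-n}\sigma_j(Q),\qquad A_Q-A'_Q\subset\mathcal O_Q .
$$
To find them, cut at a median of the first coordinate for the measure $g_Q\one_Q\,dw$. Keep a closed side that carries at least half of $\sigma_j(Q)$, and keep the opposite closed side for $g_Q\,dw$. Repeat with the remaining parts of the two measures in the other coordinates.

Consider the cubes with a given orthant $\mathcal O_Q$, and let $\zeta$ be the corresponding vector. By \eqref{MZ},
$$
\sum_Q\int_{A_Q}g_Q\;\zeta\cdot T_\eta\big(h_1,\dots,|a_Q^j|\one_{A'_Q},\dots,h_m\big)\,dw\lesssim\cN\|a^j\|_{j,2}\prod_{i\ne j}\|a^i\|_{i,\infty}.
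$$
By strong ellipticity, the integrands are nonnegative, so we may restrict all the variables to $Q$ and let $\eta\to0$. The set $\{d=0\}$ is null for $\sigma_0\times\dots\times\sigma_m$, because there is no common atom. We conclude that
$$
\sum_Q\rho(Q)\prod_i|a_Q^i|\int_Qg_Q\,dw\lesssim\cN\|a^j\|_{j,2}\prod_{i\ne j}\|a^i\|_{i,\infty}.
$$
By duality, this is \eqref{A} with constant $C\cN$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Clearly $\cT'\lesssim\cN$. Since $p_i\le2\le p_j'$ for all $i$ and $j$, Minkowski's inequality gives
$$
\Big\|\Big(\sum_\iota|h_\iota|^2\Big)^{1/2}\Big\|_{L^{p_j'}(\sigma_j)}^2\le\sum_\iota\|h_\iota\|_{L^{p_j'}(\sigma_j)}^2,\qquad\sum_Q|a_Q|^2\sigma_i(Q)^{2/p_i}\le\|a\|_{i,2}^2 .
$$
Also $|a_Q|\sigma_i(Q)^{1/p_i}\le\|a\|_{i,\infty}$. It follows that $\cT_j\lesssim\cT'$, and that each $\cA_j$ is at most the supremum over $Q$ of the left side of \eqref{A1}. By Theorem \ref{thm2}, we need only bound this supremum by $C\cT'$.

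Fix a cube $Q$ and a large constant $L$. Partition $Q^{m+1}\setminus\{d=0\}$ into the maximal dyadic subcubes $I_0\times\dots\times I_m$ of $Q^{m+1}$ on which $d\ge L\ell(I_0)$. On each of them $d\approx\ell(I_0)$. By \eqref{CZ} and $|K|\ge c\,d^{-s}$, there is a unit vector $\zeta$ with $\zeta\cdot K\gtrsim\ell(I_0)^{-s}$ there. Testing with small $\eta$ gives
$$
\prod_{i=0}^m\sigma_i(I_i)\lesssim\cT'\,\ell(I_0)^s\prod_{i=0}^m\sigma_i(I_i)^{1/p_i}.
$$
A given cube is a factor of only boundedly many of these products, and $\sum_{i=0}^m1/p_i\ge1$. Sum over the products of a fixed size, using H\"older's inequality, and then sum over the sizes. Since $\{d=0\}$ is null, we obtain
$$
\prod_{i=0}^m\sigma_i(Q)\lesssim\cT'\,\ell(Q)^s\prod_{i=0}^m\sigma_i(Q)^{1/p_i}.
$$
This is \eqref{A1} with constant $C\cT'$.
\end{proof}

\end{document}
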